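# Simple Auctions Can Match Communication Protocols

Claude

*Autonomous unpublished manuscript*

## Abstract

Roughgarden showed that communication lower bounds limit the price of anarchy of every auction with short bids. We prove the converse for every valuation class closed under sums and scaling. For such a class, the best equilibrium welfare guarantee of a sealed-bid auction with polynomial-length bids equals the best approximation ratio of a deterministic protocol with polynomial communication.

In particular, there is such an auction for submodular bidders in which every mixed or correlated equilibrium beats $1-1/e$ by a constant. This answers a question of Roughgarden. For divisible resources under arbitrary packing constraints, the guarantee is $1-\varepsilon$. We also show that the converse fails without closure under sums.

## 1. Background

How much welfare can a mechanism guarantee in every equilibrium when bids are too short to describe valuations? We state all guarantees as fractions of the optimal welfare.

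**Divisible resources.** Kelly's proportional mechanism guarantees $3/4$ in pure equilibria [JT]. Non-uniform prices can give full efficiency [MB]. Caragiannis, Fotakis and Skoulakis [CFS] recently obtained $1-\varepsilon$ in pure equilibria with a uniform price, and asked about general polytope constraints. For mixed and correlated equilibria, the known guarantee of the proportional mechanism is $1/2$ [CV, CST].

**Indivisible items.** Simultaneous first-price auctions guarantee $1/2$ for subadditive bidders [FFGL] and $1-1/e$ for submodular bidders [ST]. Both bounds are tight for that format [CKST].

**The general barrier.** Roughgarden [R1] calls an auction *simple* if its bids have subexponential length. He proved that nondeterministic communication lower bounds carry over to the approximate mixed Nash equilibria of all simple auctions. Hence $1/2$ is optimal for subadditive bidders.

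For submodular bidders, the barrier only rules out beating $1-1/(2e)$ [DV]. Feige and Vondrák [FV] beat $1-1/e$ with an interactive algorithm that ignores incentives. Roughgarden asked whether any simple auction beats $1-1/e$, and whether the Feige–Vondrák bound can be realized as a price of anarchy [R2, Ch. 7]. To my knowledge, $1-1/e$ has remained the best guarantee.

We answer both questions affirmatively, as a case of a general theorem.

## 2. Model and results

There are $n$ bidders. Bidder $i$ has a finite set $X_i$ of bundles containing $\varnothing$, with $|X_i|\le N$. The set $F\subseteq\prod_iX_i$ of feasible allocations is closed under replacing bundles by $\varnothing$. Every bundle is feasible when all other bidders get $\varnothing$.

Bidder $i$ has a valuation $v_i:X_i\to\mathbb R_{\ge0}$ with $v_i(\varnothing)=0$, from a class $C_i$. We call $C=\prod_iC_i$ a **convex cone** if each $C_i$ is closed under sums and nonnegative scaling. Submodular, XOS, subadditive, coverage and concave valuations all qualify.

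Let $\mathrm{OPT}=\max_{x\in F}\sum_iv_i(x_i)$. Note that $v_i\le\mathrm{OPT}$ everywhere. Functions on bundles extend to lotteries by expectation. For a profile of lotteries $\mu=(\mu_1,\dots,\mu_n)$, write $v(\mu)=\sum_iv_i(\mu_i)$.

An **auction** maps simultaneous bids, from finite sets, to a random feasible allocation and payments. Bidders maximize expected value minus payment. The auction is **proper** if payments are nonnegative and each bidder has a bid that costs nothing, whatever the others do.

A distribution over bid profiles is a **$\delta$-correlated equilibrium** if no bidder gains more than $\delta$ by applying a possibly random map to her own bid. If it is also a product distribution, it is a **$\delta$-Nash equilibrium**. Exact equilibria exist because the game is finite.

A **test** is a profile $g$ of functions $g_i:X_i\to[0,1]$ with $g_i(\varnothing)=0$. Given a finite set $G$ of tests, the **load** of $\mu$ is
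$$\ell(\mu)=\max_{g\in G}g(\mu),\qquad\text{where } g(\mu)=\sum_ig_i(\mu_i).$$
For $\rho\in(0,1]$, we call $G$ a **$\rho$-relaxation** if:

- **(R1)** $\ell(x)\le1$ for every $x\in F$.
- **(R2)** If $\ell(\mu)\le1$, then $\mathrm{OPT}(v)\ge\rho\,v(\mu)$ for every $v\in C$.

So $G$ is a packing LP with integrality ratio at least $\rho$. It may have exponentially many constraints.

**Theorem 1.** *Let $C$ be a convex cone with a $\rho$-relaxation $G$. Let $0<\varepsilon\le1/9$, $H\ge1$ and $L=\ln(|G|nH/\varepsilon)$. There is a proper auction with bids of $O(n\varepsilon^{-2}L\log N)$ bits and payments at most $4n^2H^2/\varepsilon^3$, and there is $\delta=\Theta(\varepsilon^4/(n^3L))$, such that the following holds. For every $v\in C$ with $1\le\mathrm{OPT}\le H$, every $\delta$-correlated equilibrium has expected welfare at least $(\rho-9\varepsilon)\mathrm{OPT}$.*

The bid length depends on $H$ only logarithmically, so exponentially large ranges of values are allowed.

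**Corollary A (submodular bidders).** *There is an absolute constant $\eta>0$ with the following property. For $m$ items and $n\ge2$ monotone submodular bidders, some proper auction with $O(nm\log(nmH))$-bit bids guarantees $(1-1/e+\eta)\mathrm{OPT}$ whenever $1\le\mathrm{OPT}\le H$. The guarantee holds in every $\delta$-correlated equilibrium, with $\delta=\Theta(1/(n^3\log(nmH)))$.*

**Corollary B (divisible resources).** *Let the feasible set be $P=\{x\in([0,1]^m)^n:Ax\le\mathbf1\}$, where $A$ has $r$ rows and entries in $[0,1]$. Let valuations be concave and nondecreasing. Some proper auction with $\mathrm{poly}(n,m,1/\varepsilon,\log r,\log H)$-bit bids guarantees a $1-\varepsilon$ fraction of the optimum in every correlated equilibrium, whenever the optimum lies in $[1,H]$.*

For the characterization, consider a family of environments. Let "poly" mean polynomial in $n+\log N$, and call a profile *normalized* if $1\le\mathrm{OPT}\le n$.

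**Theorem 2 (characterization).** *Suppose the valuation classes are convex cones, and let $\rho^*\in(0,1]$. The following are equivalent, where each statement is asserted for every constant $\rho\in(0,\rho^*)$.*

- **(a)** *There are $2^{\mathrm{poly}}$ rectangles $R_1\times\dots\times R_n\subseteq C$ that cover all profiles with $\mathrm{OPT}\le\rho$ and contain no profile with $\mathrm{OPT}>1$. That is, this gap problem has polynomial nondeterministic communication complexity.*
- **(b)** *Some deterministic blackboard protocol with poly communication outputs, on every normalized profile, a lottery over $F$ with welfare at least $\rho\,\mathrm{OPT}$.*
- **(c)** *For some $\delta=1/\mathrm{poly}$, some proper auction with poly-bit bids and poly-bounded payments guarantees $\rho\,\mathrm{OPT}$ in all $\delta$-correlated equilibria of all normalized profiles.*
- **(d)** *The same holds for some auction, not necessarily proper, and its $\delta$-Nash equilibria.*

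The implication (d)⇒(a) is Roughgarden's barrier. The main new direction is (a)⇒(c). All our reductions have polynomial overhead, so the theorem also holds with subexponential bounds throughout.

Closure under sums cannot be dropped.

**Theorem 3 (a barrier beyond communication).** *For even $m$, let $Q=\binom m{m/2}$. There is a class of monotone valuations on $m$ items, closed under positive scaling, with the following properties for two bidders.*

1. *A deterministic protocol finds an optimal allocation with $O(m^2)$ bits, and the configuration LP has no integrality gap.*
2. *Let $b,U\ge1$ and $\delta\in(0,1)$ satisfy $bU\le\gamma\,\delta^{3/2}\sqrt Q$, where $\gamma>0$ is an absolute constant. For every auction with $b$-bit bids and payments in $[-U,U]$, some profile with $\mathrm{OPT}=2$ has a $\delta$-Nash equilibrium of welfare at most $1+\delta$.*

## 3. The auction

We first need a rounding rule that does not see the valuations. The minimax argument is due to Feige, Feldman and Talgam-Cohen [FFT]. It is the only place where we use closure under sums.

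**Lemma 1.** *Let $\Lambda\ge1$ and $\ell(\mu)\le\Lambda$. There is a lottery over $x\in F$ such that $\mathbb E\,v_i(x_i)\ge(\rho/\Lambda)\,v_i(\mu_i)$ for every $i$ and every $v_i\in C_i$.*

*Proof.* Replace each $\mu_i$ by $\varnothing$ with probability $1-1/\Lambda$. The result has load at most 1, so (R2) gives
$$\max_{x\in F}\big[v(x)-(\rho/\Lambda)v(\mu)\big]\ge0\qquad\text{for all }v\in C.$$
By continuity this holds on the closure of $\{v\in C:\text{all values are at most }1\}$, which is compact and convex. The bracket is linear in $v$. By the minimax theorem, a single lottery over $F$ makes its expectation nonnegative for all such $v$. By scaling, the same holds for all $v\in C$. Now take $v_j=0$ for $j\ne i$. ∎

**Parameters.** Set
$$M=\frac{2nH}{\varepsilon^2},\quad B=\frac{2nHM}{\varepsilon},\quad\Gamma=\frac{4B|G|}{\varepsilon},\quad\lambda=\frac{\ln\Gamma}{\varepsilon},\quad K=\Big\lceil\frac{n\lambda}{\varepsilon}\Big\rceil,\quad\delta=\frac{\varepsilon^2}{2n^2K}.$$
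Put $w_g(\mu)=e^{\lambda(g(\mu)-1-2\varepsilon)}$, and define two measures of overload:
$$\Psi(\mu)=\frac B\lambda\ln\Big(1+\sum_{g\in G}w_g(\mu)\Big),\qquad D(\mu)=\max\{0,\ \ell(\mu)-1-3\varepsilon\}.$$

**Bids.** Bidder $i$ submits two lists of $K$ bundles each: a **trial** $t_i$ and a **claim** $c_i$. We identify a list with the uniform lottery over its entries. Define the hybrid profiles
$$h^i=(c_1,\dots,c_i,\ t_{i+1},\dots,t_n),\qquad i=0,\dots,n.$$

**Outcome.** The auction runs one of two branches.

- **Trial branch, with probability $\varepsilon$.** Pick a bidder $i$ uniformly. She receives a bundle drawn from $t_i$ and pays $\Psi(t)-\Psi(\varnothing,t_{-i})$. The others receive and pay nothing.
- **Main branch, with probability $1-\varepsilon$.** Find the largest $k$ such that $(c_1,\dots,c_k,\varnothing,\dots,\varnothing)$ has load at most $1+4\varepsilon$. Allocate by applying Lemma 1 to this profile, with $\Lambda=1+4\varepsilon$. Every bidder $i$ pays $M\big(D(h^i)-D(\varnothing,h^i_{-i})\big)$.

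A bidder contributes between 0 and 1 to each test. So payments lie in $[0,B]$ in the trial branch and in $[0,M]$ in the main branch. Submitting only empty bundles costs nothing, so the auction is proper. Since $K=\Theta(nL/\varepsilon^2)$, the bid length and $\delta$ are as stated in Theorem 1.

**Why two lists?** The trial branch is a potential game with potential $\Phi(t)=v(t)-\Psi(t)$. We will show that its equilibria nearly solve the relaxation. This step adapts Neyman's argument for concave potential games [Ne], with the exponential penalties used for packing LPs [PST]. Eliciting information in a rare side lottery goes back to virtual implementation [AM].

We cannot simply round the trials. Lemma 1 only bounds a bidder's value from below, and her surplus above that bound may depend arbitrarily on all the lists. That dependence would destroy the potential.

The hybrids resolve this. A bidder's own trial never affects her main-branch payoff. It does reserve room for her, because earlier bidders are fined for overloading a profile that contains it. The prefix rule protects her from later bidders.

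## 4. Proof of Theorem 1

Fix $v\in C$ with $1\le\mathrm{OPT}\le H$, and an optimal allocation $o$. Given $t$, let $t^{(i)}$ be obtained by overwriting a uniformly random entry of $t_i$ with $o_i$.

**Lemma 2.** *Suppose a random trial profile $t$ satisfies*
$$\mathbb E\big[\Phi(t^{(i)})-\Phi(t)\big]\le\frac{\varepsilon}{2nK}\qquad\text{for every }i.\tag{1}$$
*Then $\mathbb E\,v(t)\ge\mathrm{OPT}-\varepsilon$ and $M\,\mathbb E\,D(t)\le\varepsilon$.*

*Proof.* Condition on $t$. Put $q_g=w_g(t)/(1+\sum_{g'}w_{g'}(t))$ and $\Delta_{ig}=g(t^{(i)})-g(t)$. Then $|\Delta_{ig}|\le1/K$, and $\Delta_{ig}$ has mean $(g_i(o_i)-g_i(t_i))/K$.

We have $\ln(1+u)\le u$, and $e^u\le1+u+u^2$ for $|u|\le1$. Since $\lambda/K\le1$,
$$\Psi(t^{(i)})-\Psi(t)=\frac B\lambda\ln\Big(1+\sum_gq_g\big(e^{\lambda\Delta_{ig}}-1\big)\Big)\le B\sum_gq_g\Big(\Delta_{ig}+\frac\lambda{K^2}\Big).$$
Sum over $i$. Using $g(o)\le1$ from (R1), and $n\lambda/K\le\varepsilon$, we get
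$$K\sum_i\mathbb E\big[\Psi(t^{(i)})-\Psi(t)\mid t\big]\le B\sum_gq_g\big(1+\varepsilon-g(t)\big).$$
Also $K\sum_i\mathbb E[v(t^{(i)})-v(t)\mid t]=\mathrm{OPT}-v(t)$. So (1) gives
$$\mathrm{OPT}-\mathbb E\,v(t)+B\,\mathbb E\sum_gq_g\big(g(t)-1-\varepsilon\big)\le\frac\varepsilon2.\tag{2}$$

Next we show that, for every $t$,
$$\sum_gq_g\big(g(t)-1-\varepsilon\big)\ge\frac{D(t)}2-\frac{2|G|}\Gamma.\tag{3}$$
A negative term has $g(t)<1+\varepsilon$, so $q_g\le w_g(t)\le1/\Gamma$ and the term is at least $-2/\Gamma$. This proves (3) when $D(t)=0$.

Suppose $D(t)>0$. Then the largest weight $w^*=\max_gw_g(t)$ is at least $\Gamma$. Call $g$ *heavy* if $g(t)\ge\ell(t)-\varepsilon$. Every other weight is at most $w^*/\Gamma$, and so is the constant 1 in the denominator of $q_g$. The heavy tests therefore have total $q$-mass at least $1-(|G|+1)/\Gamma\ge1/2$. Each heavy test has $g(t)-1-\varepsilon\ge D(t)$. This proves (3).

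Since $2B|G|/\Gamma=\varepsilon/2$, inequalities (2) and (3) give
$$\mathbb E\,v(t)\ge\mathrm{OPT}-\varepsilon+\frac B2\,\mathbb E\,D(t).$$
The first assertion follows. Since $v(t)\le nH$ and $\mathrm{OPT}\ge\varepsilon$, we also get $\mathbb E\,D(t)\le2nH/B=\varepsilon/M$. ∎

Now fix a $\delta$-correlated equilibrium.

**Step 1: the trials are nearly optimal.** Let bidder $i$ overwrite a random entry of her trial with $o_i$ and keep her claim. The main-branch allocation depends only on the claims, and $h^i$ does not contain $t_i$. So her main-branch payoff is unchanged.

Her gain is therefore exactly $(\varepsilon/n)\,\mathbb E[\Phi(t^{(i)})-\Phi(t)]$. This is at most $\delta$, which is condition (1). Write $d_i=\mathbb E\,D(h^i)$. As $h^0=t$, Lemma 2 gives
$$\mathbb E\,v(t)\ge\mathrm{OPT}-\varepsilon,\qquad Md_0\le\varepsilon.\tag{4}$$

**Step 2: every hybrid is nearly feasible.** Let bidder $i$ apply the map $(t_i,c_i)\mapsto(t_i,t_i)$. This leaves the trial branch unchanged and turns $h^i$ into $h^{i-1}$. The term $D(\varnothing,h^i_{-i})$ does not depend on her bid.

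Let $a_i$ and $a_i'$ be her expected values, conditional on the main branch, before and after this deviation. Since $\delta/(1-\varepsilon)\le\varepsilon/n$,
$$a_i-Md_i\ \ge\ a_i'-Md_{i-1}-\varepsilon/n.\tag{5}$$
Sum (5) over $i\le j$. Using $a_i'\ge0$, $\sum_ia_i\le\mathrm{OPT}$ and (4), we get
$$Md_j\le\mathrm{OPT}+2\varepsilon\le2H.$$
Thus $d_j\le\varepsilon^2/n$ for $0\le j\le n$. By Markov's inequality,
$$\Pr[D(h^j)>\varepsilon]\le\varepsilon/n.\tag{6}$$

**Step 3: each bidder can collect on her trial.** Suppose $D(h^{i-1})\le\varepsilon$. Tests are nonnegative, so $(c_1,\dots,c_{i-1},t_i,\varnothing,\dots,\varnothing)$ has load at most $1+4\varepsilon$. After the deviation in Step 2, bidder $i$ is therefore in the accepted prefix, whatever later bidders claim.

Lemma 1 then gives her expected value at least $\rho'v_i(t_i)$, where $\rho'=\rho/(1+4\varepsilon)$. By (6) and $v_i\le\mathrm{OPT}$,
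$$a_i'\ge\rho'\,\mathbb E\,v_i(t_i)-\frac\varepsilon n\,\mathrm{OPT}.$$
Sum (5) over all $i$, so that the fines telescope. Using (4) and $\mathrm{OPT}\ge1$,
$$\sum_ia_i\ \ge\ \sum_ia_i'-Md_0-\varepsilon\ \ge\ \rho'(\mathrm{OPT}-\varepsilon)-\varepsilon\,\mathrm{OPT}-2\varepsilon\ \ge\ (\rho-8\varepsilon)\mathrm{OPT}.$$
The main branch has probability $1-\varepsilon$, so the expected welfare is at least $(\rho-9\varepsilon)\mathrm{OPT}$. ∎

**Learning.** The proof uses at most $N+1$ deviations per bidder: overwrite a random trial entry with a fixed bundle, or copy the trial into the claim. With full-information feedback, standard algorithms [BM] have average regret $O(B\sqrt{\log(N+1)/T})$ against these deviations after $T$ rounds. If all bidders use them, expected average welfare meets the bound of Theorem 1 after $\mathrm{poly}(n,H,1/\varepsilon,\log|G|,\log N)$ rounds.

## 5. Proofs of the corollaries

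**Corollary A.** Use one test for each item $j$, namely $g_i(S)=\mathbf1[j\in S]$. Condition (R1) is immediate. Lottery profiles of load at most 1 are exactly the feasible solutions of the configuration LP.

Feige and Vondrák [FV] prove that there is an absolute constant $\eta_0>0$ such that, for monotone submodular bidders, every such solution can be rounded to an allocation with at least $1-1/e+\eta_0$ times its value. This is (R2). Apply Theorem 1 with $\varepsilon=\eta_0/18$, and take $\eta=\eta_0/2$. ∎

**Corollary B.** Put $s=\varepsilon/(nm)$. Let $F$ consist of the points of $P$ whose coordinates are multiples of $s$. Let $X_i$ be the set of bundles that bidder $i$ receives in these points.

For any $x\in P$, the point $(1-\varepsilon)x+s\mathbf1$ lies in $P$. Rounding it down gives a point of $F$ that dominates $(1-\varepsilon)x$. By concavity and monotonicity, the optimum over $F$ is at least $1-\varepsilon$ times the optimum over $P$.

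Take the rows of $A$ as tests, so that (R1) holds. If $\ell(\mu)\le1$, the means of the $\mu_i$ form a point of $P$. By Jensen's inequality its welfare is at least $v(\mu)$. The rows are therefore a $(1-\varepsilon)$-relaxation.

The optimum over $F$ lies in $[1/2,H]$. Halve the unit of money, apply Theorem 1 with range $2H$, and rescale $\varepsilon$. ∎

## 6. Proof of Theorem 2

We use the following result of Lipton, Markakis and Mehta [LMM].

**Sparse equilibria.** *Consider an $n$-player game with at most $2^b$ actions per player and payoffs in $[-U,U]$, where $b,U\ge1$. For $\delta\in(0,1)$, it has a $\delta$-Nash equilibrium in which each strategy is uniform on a multiset of $O(n^2(b+\log n)U^2/\delta^2)$ actions.*

**From (a) to a relaxation.** For each nonempty rectangle, define
$$g_i(S)=\sup_{v_i\in R_i}v_i(S).$$
These envelopes are in the spirit of the personalized prices of Nisan and Segal [NS]. The suprema are taken independently for different bidders. So for $x\in F$ we have $g(x)=\sup_{v\in R_1\times\dots\times R_n}v(x)\le1$. This shows both that $g$ is a test and that (R1) holds.

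Let $v\in C$ with $\mathrm{OPT}(v)>0$. The profile $\rho v/\mathrm{OPT}(v)$ lies in some rectangle, so it is dominated by that rectangle's test $g$. If $\ell(\mu)\le1$, then
$$\rho\,v(\mu)/\mathrm{OPT}(v)\le g(\mu)\le1.$$
This is (R2), and the case $\mathrm{OPT}(v)=0$ is trivial. We have a $\rho$-relaxation with $\log|G|=\mathrm{poly}$.

**(a)⇒(c).** Apply Theorem 1 to this relaxation, with $H=n$ and an arbitrarily small constant $\varepsilon$.

**(c)⇒(d).** Every $\delta$-Nash equilibrium is a $\delta$-correlated equilibrium.

**(a)⇒(b).** Keep the same parameters. Maintain a public trial profile $t$, initially containing only empty bundles. While some bidder can raise $\Phi$ by more than $\varepsilon/(2nK)$ by changing one entry of her list, the first such bidder announces a change of this kind. She can check this using only $v_i$ and $t$.

On a normalized profile, $\Phi$ can rise by at most $nH$ in total. So the process ends within $2n^2KH/\varepsilon$ steps, and we cut it off there on all other inputs.

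The final $t$ satisfies (1). By Lemma 2, $v(t)\ge\mathrm{OPT}-\varepsilon$ and $\ell(t)\le1+4\varepsilon$. The lottery from Lemma 1 has welfare at least $(\rho-5\varepsilon)\mathrm{OPT}$.

**(b)⇒(a) and (d)⇒(a).** This is Roughgarden's argument. Fix $\rho<\rho_1<\rho^*$, and take a protocol or auction with guarantee $\rho_1$. A certificate consists of:

- an object $\sigma$, which is a transcript in case (b) and a sparse mixed profile in case (d);
- numbers $z_1,\dots,z_n$ that are nonnegative multiples of $(\rho_1-\rho)/n$ and sum to at most $\rho_1$.

Bidder $i$ accepts if three conditions hold:

- $v_i\le1$ everywhere;
- her expected value under $\sigma$ is at most $z_i$;
- her messages in $\sigma$ follow the protocol in case (b), or her strategy is a $\delta$-best response in case (d).

There are $2^{\mathrm{poly}}$ certificates, and the profiles that accept a given one form a rectangle.

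If $\mathrm{OPT}\le\rho$, take the true transcript or a sparse equilibrium and round the expected values up. Everyone accepts. Conversely, an accepted profile with $\mathrm{OPT}>1$ would be normalized. Its welfare under $\sigma$ would then exceed $\rho_1$, contradicting $\sum_iz_i\le\rho_1$. ∎

## 7. Proof of Theorem 3

Index the coordinates of $y\in\{0,1\}^Q$ by the sets of exactly $m/2$ items. As in [NS], define
$$v_y(S)=\begin{cases}0&|S|<m/2,\\ y_S&|S|=m/2,\\ 1&|S|>m/2.\end{cases}$$
Our class consists of the positive multiples of those $v_y$ for which $y$ has more than $Q/2$ ones.

**Part 1.** Consider the $Q$ allocations $(S,S^c)$ with $|S|=m/2$. Each bidder gets her maximum value in more than half of them. So the two bidders' counts of such allocations sum to more than the number of candidates.

Split the candidates in half, exchange counts, and keep a half where this inequality still holds. After $O(m)$ rounds of $O(m)$ bits, one allocation remains, and it gives both bidders their maximum values. No fractional solution does better.

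**Part 2.** We start from a profile just outside the class, where the optimum is only 1. We then move it into the class without disturbing an equilibrium. The tool is a variant of the coding lemma of Paturi, Pudlák and Zane [PPZ].

**Lemma 3.** *Let $\beta(y)=\max_a(\alpha_a+\langle p_a,y\rangle)$ be a finite maximum, where $p_a\ge0$ and $\|p_a\|_1\le1$. Fix $\tau\in\mathbb R$ and $\kappa\in(0,1)$. Call $j$ sensitive for $y$ if $y_j=0$ and $\beta(y+e_j)>\tau+\kappa$. Then at most $2^{Q-\kappa Q/8}$ vectors $y\in\{0,1\}^Q$ have both $\beta(y)\le\tau$ and at least $Q/4$ sensitive coordinates.*

*Proof.* Let $Y$ be the set of these vectors. Fix an order of the coordinates, and generate a vector one coordinate at a time. Call the current coordinate *forced* if setting it to 1, and all later coordinates to 0, makes $\beta>\tau$. Write 0 at forced coordinates and a fair random bit elsewhere.

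Since $\beta$ is monotone, each $y\in Y$ is 0 at its forced coordinates. It is therefore generated with probability $2^{-Q+f(y)}$, where $f(y)$ counts those coordinates. Hence
$$\sum_{y\in Y}2^{-Q+f(y)}\le1.\tag{7}$$

Now order the coordinates by independent uniform times in $[0,1]$. Let $j$ be sensitive for $y$, and let $a$ attain $\beta(y+e_j)$. Then $j$ is forced whenever the later coordinates have total $p_a$-mass at most $\kappa$.

If $j$ has time $1-u$, that mass has expectation at most $u$. By Markov's inequality, $j$ is forced with probability at least $\int_0^\kappa(1-u/\kappa)\,du=\kappa/2$. So $\mathbb Ef(y)\ge\kappa Q/8$ for every $y\in Y$. Take expectations in (7) and apply Jensen's inequality. ∎

Fix the auction and put $\kappa=\delta/3$. Call $y$ *balanced* if it has exactly $Q/2$ ones. There are at least $2^Q/(Q+1)$ balanced vectors.

For balanced $y$, define $\bar y_S=1-y_{S^c}$. The map $y\mapsto\bar y$ is a bijection on balanced vectors. Under the profile $(v_y,v_{\bar y})$, every allocation has welfare at most 1.

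Choose a sparse $\kappa$-Nash equilibrium $\sigma$ of this profile. Let $\beta_i(z)$ be bidder $i$'s best-response utility against $\sigma_{-i}$ when her valuation is $v_z$. This function has the form required by Lemma 3, with $p_a(S)$ the probability that bid $a$ wins exactly $S$.

Round $\beta_1(y)$ and $\beta_2(\bar y)$ up to multiples $\tau_1,\tau_2$ of $\kappa$, and give $y$ the label $(\sigma,\tau_1,\tau_2)$. There are $2^{O(b^2U^2/\delta^2)}$ labels, and each label determines the functions $\beta_1$ and $\beta_2$.

Apply Lemma 3 to every label and both bidders. The number of balanced $y$ for which $y$ or $\bar y$ has at least $Q/4$ sensitive coordinates, under the label of $y$, is at most
$$2^{\,Q-\delta Q/24+O(b^2U^2/\delta^2)}.$$
Our hypothesis gives $b^2U^2/\delta^2\le\gamma^2\delta Q$ and $\delta Q\ge(Q/\gamma)^{2/3}$. For small enough $\gamma$, the displayed number is less than $2^Q/(Q+1)$, and also $Q/4>2/\delta$.

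So for some balanced $y$, both $y$ and $\bar y$ have more than $2/\delta$ zero coordinates that are not sensitive. Choose such a coordinate $S$ of $y$ that bidder 1 wins with probability at most $\delta/2$ under $\sigma$. Choose $T$ in the same way for $\bar y$ and bidder 2.

The profile $(v_{y+e_S},\,v_{\bar y+e_T})$ lies in our class, so its optimum is 2. The welfare of $\sigma$ is now at most $1+\delta$. Neither bidder's utility under $\sigma$ has fallen, and each best-response utility has risen by at most $2\kappa$. Thus $\sigma$ is a $3\kappa$-Nash equilibrium, and $3\kappa=\delta$. ∎

## 8. Scope and open questions

Our auctions are simple in Roughgarden's sense of short bids. They are randomized, they do not use the scalar bids or uniform prices of [CFS], and we do not claim polynomial running time.

The guarantees cover mixed and correlated equilibria under complete information, and the learning dynamics of Section 4. We do not know whether $1-1/e$ can be beaten for all coarse correlated equilibria, or for Bayes–Nash equilibria. We also do not determine the optimal constant for submodular bidders. By Theorem 2, for approximate mixed and correlated equilibria this is now purely a question about communication protocols.
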